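# A sharp form of Bertini's irreducibility theorem for pencils

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero, a pencil of hypersurfaces of degree $d$ with irreducible general member has at most $3(d-1)$ reducible members. No assumption is made on the base locus or the singularities, and the bound is attained for every $d$. The best previous bound was Ruppert's $d^2-1$. We also prove a bound linear in $d$ for the total order of reducibility of an arbitrary one-parameter family.

## 1. Introduction

We work over an algebraically closed field of characteristic zero. A form is *reducible* if it is a product of two non-constant forms, possibly equal.

By the theorems of Bertini and Noether, an absolutely irreducible polynomial depending on a parameter stays irreducible under all but finitely many specializations. How many exceptions can there be? These exceptions are the case left aside in the genus specialization theorems of Falkensteiner and Sendra [FS], which hold in positive genus only up to irreducibility.

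**Previous results.** Consider a pencil of plane curves of degree $d$ with irreducible general member.

- Poincaré [Po] bounded the number of reducible members by $(2d-1)^2+2d+2$.
- Ruppert [Ru] improved this to $d^2-1$ and constructed pencils with $3(d-1)$ reducible members.
- Lorenzini [Lo] and Vistoli [Vi] proved the bound $d^2-1$ for the *total order of reducibility* $\rho=\sum_t(\#\{\text{components of }F_t\}-1)$. Busé and Chèze [BC] extended it to count multiplicities. Whether it is optimal for $d\ge4$ is asked in [Vi, p. 254], [AHS, Question 1] and [BC].

Better bounds were known under extra hypotheses. Stein [St] treated the pencils $f-t$ with $f$ a polynomial. Members with components of small degree are treated in [Yu, CL, Su]. If the pencil has a smooth member, the bound $3(d-1)$ follows from the degree $3(d-1)^2$ of the discriminant. That argument says nothing about pencils inside the discriminant, and to my knowledge no subquadratic bound was known in general.

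**Theorem A.** *A pencil of forms of degree $d\ge2$, in three or more variables, that has an irreducible member has at most $3(d-1)$ reducible members.*

This is sharp for every $d$. For $d=2$, take the conics through four general points. For $d\ge3$, Ruppert's example is a general pencil in the net
$$a\,x(y^{d-1}-z^{d-1})+b\,y(z^{d-1}-x^{d-1})+c\,z(x^{d-1}-y^{d-1}).$$
If $\zeta^{d-1}=1$, the line $x=\zeta y$ is a component exactly when $b=\zeta a$, and likewise after permuting cyclically.

Let $\Omega(F)$ be the number of irreducible factors of $F$, counted with multiplicity.

**Theorem B.** *Let $F_t$ be a form of degree $d\ge2$ whose coefficients are binary forms of degree $h\ge1$ in $t\in\mathbb P^1$ without a common zero. If some $F_t$ is irreducible, then*
$$\sum_{t\in\mathbb P^1}\bigl(\Omega(F_t)-1\bigr)\le 39\,dh .$$

Ruppert's criterion [Ru, BC] gives $(d^2-1)h$ here. Base change of his example gives families with $3(d-1)h$ reducible members. So Theorem B is optimal up to the constant, which I do not determine. In particular the maximum of $\rho$ grows linearly in $d$.

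**Method.** As in earlier work on pencils, each reducible member uses up part of the Euler characteristic of a fibred surface. The new step is to measure this part by restricting adjoint curves, degree by degree, to a general line. A member that uses too little forces a definite proportion of certain determinants to vanish, so such members are rare. Members containing a line are handled by Langer's inequality and a lattice estimate.

By the Lefschetz principle we work over $\mathbb C$. Restricting to a general plane reduces both theorems to plane curves. (In Theorem B, remove any common factor in $t$ that appears; this only lowers $h$.) We write $x_+=\max(x,0)$.

## 2. Tools

We use standard facts on fibred surfaces [BHPV] and the following three results.

**Uniform position** [ACGH, III.1]. Fix a linear series on the normalization of an integral plane curve $C$. For a general line $\ell$, subsets of $C\cap\ell$ of equal size impose equally many conditions on the series.

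**Castelnuovo's bound** [Ha, Ch. 3]. An integral non-degenerate curve of degree $n<2r$ in $\mathbb P^r$ has arithmetic genus at most $n-r$.

**Langer's inequality** [La, Prop. 11.3.1]. Given $N$ distinct lines in $\mathbb P^2_{\mathbb C}$, let $t_r$ be the number of points on exactly $r$ of them. If $t_r=0$ for $r>2N/3$, then $\sum_{r\ge2}rt_r\ge N^2/3+N$.

### Singular fibres

Let $X\to\mathbb P^1$ be a fibration of a smooth projective surface, with connected fibres $\Phi_t$ of genus $g$, and let $K=K_X$. Let $\Theta_t$ be the reduced fibre, with components $C_1,\dots,C_{v_t}$ of geometric genera $\gamma(C_i)$. Put
$$Z_t=\Phi_t-\Theta_t,\qquad \delta_t=\chi_{\rm top}(\Phi_t)-(2-2g).$$

**Lemma 1.** *We have $K\cdot Z_t-Z_t^2=2(g-p_a(\Theta_t))\ge0$, and*
$$\delta_t\ge 2(g-p_a(\Theta_t))+\sum_{i<j}C_i\cdot C_j\ \ge\ 2(g-p_a(\Theta_t))+v_t-1,\tag{1}$$
$$\delta_t\ge (g-p_a(\Theta_t))+g-\sum_i\gamma(C_i)+v_t-1.\tag{2}$$

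*Proof.* The identity is adjunction. Non-negativity follows from $H^0(\omega_{\Theta_t})\subset H^0(\omega_{\Phi_t})$, the latter having dimension $g$.

The number $\delta_t-2(g-p_a(\Theta_t))$ is the sum of the Milnor numbers of $\Theta_t$. By Milnor's formula it is at least the sum of the delta invariants. That sum equals $p_a(\Theta_t)-\sum\gamma(C_i)+v_t-1$ and is at least $\sum_{i<j}C_i\cdot C_j$. ∎

### Three elementary lemmas

**Lemma 2.** *Let $U$ be a $u$-dimensional space of binary forms of degree $u-1+c$, with $1\le u\le d$. Consider a pencil of binary forms of degree $d$. Suppose some member has $d$ distinct roots, any $u$ of which impose independent conditions on $U$. For each member with distinct roots, let $\varepsilon_t$ be the mean of $\dim\{G\in U:G|_T=0\}$ over all $u$-element sets $T$ of its roots. Then*
$$\sum_t\varepsilon_t\le cu/d .$$

*Proof.* Let $G_1,\dots,G_u$ be a basis of $U$. For $z_i\in\mathbb C^2$, the quotient
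$$\det(G_i(z_j))\Big/\prod_{i<j}\det(z_i,z_j)$$
is a symmetric polynomial, homogeneous of degree $c$ in each $z_j$. Its product over all $u$-element subsets of $\{z_1,\dots,z_d\}$ is therefore a form of degree $c\binom{d-1}{u-1}$ in the coefficients of the binary form with roots $z_1,\dots,z_d$. By hypothesis this form is not identically zero on the pencil.

Near a member with distinct roots, the roots are holomorphic in $t$, and a determinant vanishes to order at least its corank. Hence $\binom du\sum\varepsilon_t\le c\binom{d-1}{u-1}$. ∎

**Lemma 3.** *Let $|A|=a$, $|B|=b$ and $d=a+b$. Let $T$ be a uniformly random $u$-element subset of $A\sqcup B$, and put $\xi=|T\cap A|$. Let $p$ be an integer with $1\le p\le a-2$.*

*(i) If $b\ge a$, or if $1\le u-p\le b-2$, then $\Pr(\xi\ne p)\ge2/5$.*

*(ii) If $1\le u-p-1\le b-2$, then $\Pr(\xi\notin\{p,p+1\})\ge u/(6d)$.*

*Proof.* Write $\pi_i=\Pr(\xi=i)$, which is proportional to $\binom ai\binom b{u-i}$.

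(i) We may assume $\pi_p>0$. Put $p'=a-p$, $q=u-p$, $q'=b-q$. Then
$$\frac{\pi_{p+1}}{\pi_p}=\frac{p'q}{(p+1)(q'+1)},\qquad \frac{\pi_{p-1}}{\pi_p}=\frac{pq'}{(p'+1)(q+1)} .$$
If $q,q'\ge1$, one of them is at least $2$. The product of the two ratios is then at least $1/9$, so their sum is at least $2/3$. If $qq'=0$, we are in the case $b\ge a$, and one ratio is at least $1$. Either way $\pi_p\le3/5$.

(ii) Now put $q=u-p-1$, $p'=a-p-1$, $q'=b-q-1$. These are all positive, and $r:=d-u=p'+q'+1\ge3$. We have
$$\frac{\pi_{p-1}}{\pi_p}=\frac{pq'}{(p'+2)(q+2)},\quad 
\frac{\pi_{p+1}}{\pi_p}=\frac{(p'+1)(q+1)}{(p+1)(q'+1)},\quad 
\frac{\pi_{p+2}}{\pi_{p+1}}=\frac{p'q}{(p+2)(q'+2)}.$$
It suffices to prove
$$R:=\frac{\pi_{p-1}+\pi_{p+2}}{\pi_p+\pi_{p+1}}\ge\frac u{5u+6r}.$$
Set $\psi(x,y)=\frac{x}{x+1}\cdot\frac{y+1}{y+2}$. Then
$$\pi_{p-1}=\psi(p,q)\psi(q',p')\frac{\pi_p^2}{\pi_{p+1}},\qquad 
\pi_{p+2}=\psi(q,p)\psi(p',q')\frac{\pi_{p+1}^2}{\pi_p}.$$
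Since $x^2/y+y^2/x\ge x+y$, the ratio $R$ is at least the smaller of these two products of $\psi$'s.

For positive integers, $\psi(x,y)\ge\frac{x+y}{2(x+y+1)}\ge\frac13$. Indeed, the first inequality is an equality for $x=1$, while $\psi(2,1)=4/9$ and otherwise $\psi\ge1/2$. Thus $R\ge\frac{(u-1)(r-1)}{4ur}$. There are four cases.

- If $r\ge5$, then $R\ge\frac{u-1}{5u}\ge\frac u{5u+30}$.
- If $u\le11$, then $R\ge\frac{u-1}{6u}\ge\frac u{5u+18}$, as $u\ge3$.
- If $u\ge12$ and $p,q\ge2$, then $\psi(p,q),\psi(q,p)\ge3/5$, so $R\ge1/5$.
- Otherwise $r\le4$, $u\ge12$ and, after exchanging $A$ and $B$ if necessary, $p=1$. Then $q\ge10$ and $q'\le2$. So $\pi_{p+1}\ge\pi_p$ and $\pi_{p+2}\ge\frac56\pi_{p+1}$, giving $R\ge5/12$. ∎

**Lemma 4.** *Let $m_1,\dots,m_k$ be positive integers with sum $d'<2k$. Let $a_1,\dots,a_k$ be integers with sum $\alpha$, where $0<\alpha<d'$. Then*
$$\sum_i(a_i-\alpha m_i/d')^2\ge k(k-1)/d'^2 .$$

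*Proof.* Replacing $a_i$ by $m_i-a_i$ if necessary, assume $\alpha\le d'/2<k$. The number $s$ of positive $a_i$ then satisfies $0<s<k$. Let $w=-\sum_{a_i\le0}a_i$, so that $\alpha+w\ge s$. The numbers $x_i=a_i-\alpha m_i/d'$ sum to zero, and
$$\sum_{a_i>0}x_i=-\sum_{a_i\le0}x_i\ge\frac{\alpha(k-s)}{d'}+w\ge\frac{s(k-s)}{d'} .$$
Cauchy–Schwarz on each of the two groups gives $\sum x_i^2\ge ks(k-s)/d'^2$. ∎

## 3. Proof of Theorem A

Suppose $S\subset\mathbb P^1$ is a set of exactly $3d-2$ parameters with $F_t$ reducible. We derive a contradiction.

### 3.1. The fibred surface

Blow up the base points $p_1,\dots,p_n$ successively, including infinitely near ones. Let $H$ be the class of a line, $E_i$ the total exceptional classes, and $\widetilde C$ the strict transform of a plane curve $C$. We obtain a fibration $X\to\mathbb P^1$ with fibre class
$$\Phi=dH-\sum m_iE_i,\qquad m_i\ge1,\qquad \sum m_i^2=d^2,\qquad\sum m_i=3d+2g-2 .$$
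Put $\mu=\sum(m_i-1)$. Since $\chi_{\rm top}(X)=n+3$,
$$\sum_t\delta_t=6g+3(d-1)-\mu.\tag{3}$$

We record two facts.

**(a)** A fibre component contracted in $\mathbb P^2$ is smooth and rational, with $K$-degree at least $0$. Indeed, a contracted $(-1)$-curve is some $E_i$, and $\Phi\cdot E_i>0$.

**(b)** If $t\in S$ and $v_t=1$, then $F_t=C^\nu$ with $\nu\ge2$, and $2g-2=\nu(2p_a(\widetilde C)-2)$. Hence $g\ge1$ and $\deg C\ge3$.

If $g=0$, then (b) and (1) give $\delta_t\ge1$ on $S$, contradicting (3). So $g\ge1$.

### 3.2. The adjoint filtration

Regard $I_j=H^0(X,jH-\sum(m_i-1)E_i)$ as a space of ternary forms of degree $j$. These spaces form a homogeneous ideal, and $I_{d-3}=H^0(K+\Phi)$ has dimension $g$. Let $j_0$ be least with $I_{j_0}\ne0$, and put
$$e=d-1-j_0\ge2 .$$
All sums over $j$ run over the $e-1$ values $j_0\le j\le d-3$. Each class $H-E_i$ is effective, so
$$j_0\le\mu.\tag{4}$$

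Let $P_j$ be the greatest common divisor of $I_j$, and let $\beta_j=\deg P_j$. Note that $P_j\mid P_{j-1}$ for $j>j_0$. Let $\beta_j(t)$ be the total degree of the distinct irreducible factors of $F_t$ that divide $P_j$. Distinct members are coprime, so $\sum_t\beta_j(t)\le\beta_j$.

Choose a general line $\ell$. In particular:

- it avoids the base points of the pencil and of each system $I_j/P_j$;
- it is transversal to the reduced curve of each $F_t$, $t\in S$, and avoids $C\cap P_j$ for each component $C\nmid P_j$ of such a curve;
- uniform position holds for all the $I_j$ on one fixed irreducible member.

Let $U_j=I_j|_\ell$ and $u_j=\dim U_j$. The kernel of $I_j\to U_j$ is $\ell I_{j-1}$, so $\sum u_j=g$. Write $U_j=P_j|_\ell\cdot U_j'$. Then $U'_j$ is base-point-free of degree $u_j-1+c_j$, where
$$c_j=j+1-\beta_j-u_j\ge0 .$$
Since $j<d$, any $d$ distinct points of $\ell$ impose $u_j$ conditions on $U_j$. By uniform position, Lemma 2 applies to $U'_j$ and the pencil $F_t|_\ell$.

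Substituting $g=\sum(j+1-\beta_j-c_j)$ in (3) gives
$$\sum_t\delta_t+\mu+6\sum_j(\beta_j+c_j)=3(d-1)(2e-1)-3e(e-1).$$
Define the *deficit* of $t\in S$ by
$$D_t=2e-1-\delta_t-2\sum_j\beta_j(t).$$
As $|S|=3(d-1)+1$ and every $\delta_t\ge0$, we obtain
$$\boxed{\ \sum_{t\in S}D_t\ \ge\ 3e^2-e-1+\mu+4\sum_j\beta_j+6\sum_jc_j.\ }\tag{5}$$
The rest of the proof shows that the deficits cannot be this large.

Let $S_1$ consist of the $t\in S$ for which $F_t$ is reduced and contains a line. Let $S_2=S\setminus S_1$.

### 3.3. The members in $S_2$

**Proposition 5.** $\displaystyle\sum_{t\in S_2}D_t\le 6\sum_jc_j+4\beta_{j_0}+j_0+(|S_2|-3j_0)_+ .$

*Proof.* For a squarefree factor $A$ of $F_t$, let $r_j(A)$ be the number of conditions that $A\cap\ell$ imposes on $U_j$. The restriction map $I_j\cap(A)\to U_j$ has kernel $\ell\,(I_{j-1}\cap(A))$ and image of dimension at most $u_j-r_j(A)$. Hence
$$\dim\bigl(I_{d-3}\cap(A)\bigr)\le g-\sum_jr_j(A).\tag{6}$$
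Call $t$ *pinched* if $\beta_{j_0}(t)=0$ and the morphism defined by $U'_{j_0}$ identifies two distinct points of $F_t\cap\ell$.

*Step 1: non-reduced members.* Let $C$ be a multiple component of $F_t$. The subspace $H^0(K+\Theta_t)\subset I_{d-3}$ has dimension $p_a(\Theta_t)$ and consists of multiples of $C$. By (1) and (6),
$$D_t\le 2e-v_t-2\sum_j\bigl(r_j(C)+\beta_j(t)\bigr).$$
Each of the $e-1$ summands is at least $1$. If $v_t=1$, then by (b) the summand at $j_0$ is at least $2$, unless $t$ is pinched. Thus for non-reduced members
$$D_t\le0,\quad\text{unless $v_t=1$ and $t$ is pinched, in which case }D_t\le1.\tag{7}$$

*Step 2: reduced members without lines.* Fix a factorization $F_t=AB$ with degrees $a,b\ge2$. For each component $C$ of $F_t$, the subspace $H^0(K+\widetilde C)\subset I_{d-3}$ has dimension $p_a(\widetilde C)$. Its elements are $F_t/C$ times forms of degree $\deg C-3$, so these subspaces are linearly independent. Each lies in $(A)$ or in $(B)$. Now (2), (a) and (6) give
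$$\delta_t\ge1+\sum_j\tau_j(t),\qquad \tau_j(t):=r_j(A)+r_j(B)-u_j\ge0 .$$

Put $j^-=\max(j-1,j_0)$, and call $(t,j)$ *clean* if $\beta_{j^-}(t)=0$. If $(t,j)$ is not clean, then $\beta_{j^-}(t)\ge2$, since $F_t$ contains no line. Each index occurs as $j^-$ at most twice. Therefore
$$D_t\le\sum_{j:\ (t,j)\text{ clean}}(2-\tau_j(t))_+ .\tag{8}$$

Let $(t,j)$ be clean. Then $P_j$ has no zero on $F_t\cap\ell$, so subsets of $F_t\cap\ell$ impose the same conditions on $U_j$ as on $U'_j$. In particular $r_j(A),r_j(B)\ge1$.

The elements of $U_j$ vanishing on $B\cap\ell$ form a space of dimension $p=u_j-r_j(B)$. Those vanishing on $A\cap\ell$ form a space of dimension $q=u_j-r_j(A)$. Because $j\le d-3$, we have $p\le a-2$ and $q\le b-2$. A set $T\subset F_t\cap\ell$ is annihilated by a non-zero element of $U_j$ whenever $|T\cap A|<p$ or $|T\cap B|<q$. Let $\varepsilon_j(t)$ be the mean defined in Lemma 2.

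- If $\tau_j(t)=0$, then $p,q\ge1$ and $p+q=u_j$. Lemma 3(i) gives $\varepsilon_j(t)\ge2/5$.
- If $\tau_j(t)=1$ and $r_j(A),r_j(B)\ge2$, then $p,q\ge1$ and $p+q=u_j-1$. Lemma 3(ii) gives $\varepsilon_j(t)\ge u_j/(6d)$.

The condition $r_j(A),r_j(B)\ge2$ is automatic for $j>j_0$. In that case $U_j$ contains all linear multiples of $U_{j-1}$, which has no base point on $F_t\cap\ell$. The condition also holds for $j=j_0$ when $t$ is not pinched. In these cases $(2-\tau_j(t))_+\le6d\,\varepsilon_j(t)/u_j$, so Lemma 2 yields
$$\sum_t(2-\tau_j(t))_+\le6c_j.\tag{9}$$
Here $t$ ranges over the members of Step 2 with $(t,j)$ clean, omitting the pinched ones if $j=j_0$.

*Step 3: the level $j_0$.* Write $u,c,\beta$ for $u_{j_0},c_{j_0},\beta_{j_0}$.

Suppose $2(u-1)>j_0$. The morphism $\ell\to\mathbb P^{u-1}$ is given by forms of degree $u-1+c<2(u-1)$. Its image has degree at least $u-1$, so the morphism is birational onto its image. By Castelnuovo's bound, the image has arithmetic genus at most $c$. Distinct pinched members give disjoint pairs of identified points, so at most $c$ members are pinched. By (7)–(9),
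$$\sum_{S_2}D_t\le6\sum c_j+2c,$$
and $2c\le2(j_0+1-u)<j_0$. This proves the proposition in this case.

Suppose instead $2(u-1)\le j_0$, so that $u<d/2$. By Lemma 2, at most $\frac52cu/d\le2c$ clean pairs $(t,j_0)$ have $\tau_{j_0}(t)=0$. Using (7), (8), and (9) for $j>j_0$, we get
$$\sum_{S_2}D_t\le6\sum_{j>j_0}c_j+|S_2|+2c .$$
The proposition follows, since $3j_0\le j_0+4(j_0+1-u)=j_0+4\beta+4c$. ∎

Put $N=|S_1|$. Then $|S_2|-3j_0=3e+1-N$, so (5) and Proposition 5 give
$$\sum_{t\in S_1}D_t\ge3e^2-e-1+(\mu-j_0)-(3e+1-N)_+ .\tag{10}$$

### 3.4. Many lines are concurrent

For $t\in S_1$, choose a line $L_t\subset F_t$ and put $k_t=-\widetilde L_t^{\,2}\ge1$. The line passes through exactly $k_t+1$ of the $p_i$, and their $m_i$ sum to $d$. We claim that, for any such choice,
$$D_t\le2e-1-k_t-2(e-k_t)_+\le e-1.\tag{11}$$

Since $F_t$ is reduced, $Z_t=\sum z_iE_i$ for some integers $z_i$, and $K\cdot Z_t\ge0$ by (a). Also $\widetilde L_t\cdot Z_t\le\sum z_i^2=-Z_t^2$. So Lemma 1 gives
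$$\delta_t\ge\widetilde L_t\cdot Z_t+\widetilde L_t\cdot(\Theta_t-\widetilde L_t)=k_t .$$
Moreover, $\widetilde L_t\cdot(jH-\sum(m_i-1)E_i)=j-d+k_t+1$. This is negative for $(e-k_t)_+$ of our values of $j$, and for these $L_t\mid P_j$. This proves (11).

If $N\le3e+1$, then
$$\sum_{S_1}D_t+(3e+1-N)\le(3e+1)(e-1)<3e^2-e-1,$$
contradicting (10) and (4). So $N\ge3e+2$, and the last term of (10) vanishes.

The $N$ lines $L_t$ lie in distinct members, so they meet only at base points. If no point lies on more than $2N/3$ of them, Langer's inequality gives $\sum(k_t+1)\ge N^2/3+N$. Then
$$\sum_{S_1}D_t\le(2e-1)N-\frac{N^2}3=3e^2-N-\frac{(N-3e)^2}3<3e^2-e-1,$$
again a contradiction.

Hence some base point, which we take to be $p_1$, lies on more than $2N/3>2e$ of the lines $L_t$.

### 3.5. The concurrent case

Put $m=m_1$, $M=H-E_1$ and $d'=M\cdot\Phi=d-m$. Forms in $I_j$ have multiplicity at least $m-1$ at $p_1$. So $j_0\ge m-1$, that is, $d'\ge e$.

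A line through $p_1$ contained in a member has class $M-\sum_{i\in\Lambda}E_i$, where $\Lambda\subset\{2,\dots,n\}$ and $\sum_\Lambda m_i=d'$. Different lines have disjoint sets $\Lambda$. Since $\sum_{i\ge2}m_i\le d^2-m^2$, there are at most $d+m$ such lines.

Let $S_v$ consist of the $t\in S_1$ for which $F_t$ contains a line through $p_1$. For these $t$, re-choose $L_t$ to be such a line, with index set $\Lambda_t$ of size $k_t$. Let $S_h$ consist of the $t\in S$ for which $F_t$ contains no line through $p_1$. Then
$$|S_h|\ge3d-2-(d+m)\ge2d'-1.\tag{12}$$

*Step 1: the members in $S_v$ carry a large deficit.* For $t\in S_v$ put
$$\kappa_t=\min(e,k_t),\qquad x_t=2\kappa_t-1-d' .$$
By (11) and the disjointness of the $\Lambda_t$,
$$D_t\le x_t+(d'-k_t),\qquad \mu\ge m-1+\sum_{S_v}(d'-k_t).\tag{13}$$
For $t\in S_1\setminus S_v$, the line $L_t$ meets more than $2e$ concurrent lines in distinct base points. So $k_t\ge2e$ and $D_t<0$. As $j_0=m-1+d'-e$, inequalities (10) and (13) give
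$$\sum_{S_v}x_t\ge3e^2-1-d' .$$
If $d'\ge2e-1$, then each $x_t\le2e-1-d'\le0$, so this non-empty sum is at most $2e-1-d'$. That is impossible. Therefore $e\le d'\le2e-2$, and for some $y\ge0$,
$$\Xi:=\sum_{S_v}(x_t)_+=3e^2-1-d'+y\ \ge\ 3e^2-2e+1+y.\tag{14}$$

*Step 2: a lattice estimate.* Put $Q=27\Xi/(32e)$. We claim that every integral divisor $A$ supported on $\Phi_s$, $s\in S_h$, with $0<A\cdot M<d'$ satisfies
$$-A^2\ge Q.\tag{15}$$

Let $\alpha=A\cdot M$ and $a_i=A\cdot E_i$. The class $A-\frac\alpha{d'}\Phi$ is orthogonal to $M$ and has the same square as $A$. Hence
$$-A^2=\sum_{i\ge2}(a_i-\alpha m_i/d')^2 .$$
For $t\in S_v$, the equation $A\cdot\widetilde L_t=0$ says that $\sum_{\Lambda_t}a_i=\alpha$. If $x_t>0$, then $2k_t>d'$ and $\kappa_t\ge2$. By Lemma 4, the indices in $\Lambda_t$ then contribute at least $\kappa_t(\kappa_t-1)/d'^2$.

The inequality of the means, applied to $d'/2,\ d'/2,\ x_t$, gives
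$$d'^2x_t\le\tfrac{32}{27}\bigl(\kappa_t-\tfrac12\bigr)^3\le\tfrac{32}{27}\kappa_t^2(\kappa_t-1)\le\tfrac{32e}{27}\kappa_t(\kappa_t-1).$$
So $\Lambda_t$ contributes at least $27x_t/(32e)$. Summing over $t$ proves (15).

*Step 3: the members in $S_h$.* Let $s\in S_h$. Every component $C$ of $F_s$ has $M\cdot\widetilde C>0$, and $M$ is nef.

Suppose $F_s$ is reduced, with components $C_1,\dots,C_\nu$, where $\nu\ge2$. Then (15) applies to each $\widetilde C_i$. By (2), adjunction and (a),
$$\delta_s\ge g-1-\sum_i(p_a(\widetilde C_i)-1)=\tfrac12\Bigl(K\cdot\bigl(\Phi_s-\sum\widetilde C_i\bigr)-\sum\widetilde C_i^{\,2}\Bigr)\ge Q .$$

Suppose $F_s$ is non-reduced. Then (15) applies to $Z_s$. Since $g\ge1$, a component of $\Phi_s$ of negative $K$-degree is a $(-1)$-curve, and by (a) it has positive $M$-degree. Thus $K\cdot Z_s\ge-M\cdot Z_s$, and Lemma 1 gives $\delta_s\ge Q-M\cdot Z_s$.

A general member of $|M|$ is a smooth rational curve of degree $d'$ over $\mathbb P^1$. Riemann–Hurwitz gives $\sum_sM\cdot Z_s\le2d'-2$. Hence
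$$\sum_{S_h}D_s\le|S_h|(2e-1-Q)+2d'-2.\tag{16}$$

*Step 4: conclusion.* The members in $S\setminus(S_v\cup S_h)$ are non-reduced and contain a line, so they have $D_t\le0$ by (b) and (7). Combining (5), (13), (14) and (16) gives
$$|S_h|\,(Q-2e+1)\le y+d'+e-2.\tag{17}$$
On the other hand, (12) and (14) give
$$|S_h|\,(Q-2e+1)\ge(2d'-1)\,\frac{17e^2-22e+27+27y}{32e}.$$
The coefficient of $y$ here exceeds $1$, because $d'\ge e\ge2$.

If $e\ge3$, then $17e^2-22e+27\ge32e$, so the right side is at least $y+2d'-1>y+d'+e-2$. If $e=2$, then $d'=2$, and the right side is at least $y+153/64>y+2$. Both cases contradict (17). Theorem A is proved. ∎

## 4. Proof of Theorem B

Let $n_t$ be the number of irreducible factors of $F_t$ that have multiplicity one and degree at most $d/2$. Then
$$\Omega(F_t)-1\le n_t+2\deg(F_t/F_t^{\rm red}).$$
The discriminant of $F_t$ restricted to a general line has degree $2(d-1)h$ in $t$. It vanishes at $t$ to order at least $\deg(F_t/F_t^{\rm red})$. So it suffices to prove
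$$\sum_t n_t\le35dh.\tag{18}$$

Let $Y\subset\mathbb P^1\times\mathbb P^2$ be the total space of the family, and let $X$ be the minimal resolution of its normalization. Let $f:X\to\mathbb P^1$ be the fibration, $g$ its genus, $H$ the pull-back of a line, and $\omega=K_X+2\Phi$. Put $\lambda=\deg f_*\omega$. Adjunction on $Y$ embeds $f_*\omega$ in a sum of copies of $\mathcal O(h)$, so $\lambda\le gh$.

The preimage $\Gamma$ of a general line is smooth, irreducible, and birational to a curve of bidegree $(h,d)$. Its genus is at most $(d-1)(h-1)$, so
$$(\omega+H)\cdot H=2g(\Gamma)-2+2d\le2dh.\tag{19}$$

**Genus zero.** The class $\omega+H=K_X+H+2\Phi$ is nef, by the cone theorem. Indeed, $H+2\Phi$ has degree at least $1$ on every $(-1)$-curve, by minimality, and degree at least $2$ on a fibre of any ruling. Thus $(\omega+H)^2\ge0$, and by (19)
$$\sum_t(v_t-1)=-\omega^2\le4dh .$$
Since $n_t\le2(v_t-1)$, (18) follows. From now on $g\ge1$.

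**The determinants.** For $s\ge0$ put
$$\mathcal U_s=f_*(\omega-s\Gamma)\big/f_*(\omega-(s+1)\Gamma)\ \subset\ f_*\bigl((\omega-s\Gamma)|_\Gamma\bigr).$$
These are vector bundles. Their ranks $u_s$ sum to $g$ and their degrees sum to $\lambda$.

Let $\pi:B\to\mathbb P^1$ be a Galois closure of $\Gamma\to\mathbb P^1$, with its $d$ maps $z_i:B\to\Gamma$. For each $u_s$-element set $T\subset\{1,\dots,d\}$, consider the evaluation map
$$\pi^*\mathcal U_s\longrightarrow\bigoplus_{i\in T}z_i^*(\omega-s\Gamma).$$
Its determinant is non-zero, by uniform position on a general fibre. Count its zeros above $t$ with multiplicity, divide by $\deg\pi$, average over $T$, and sum over $s$. Call the result $o_t$. Comparing degrees and using (19),
$$\sum_to_t=\sum_s\frac{u_s}d(\omega-sH)\cdot H-\lambda\le2gh-\lambda.\tag{20}$$

**A lower bound for $o_t$.** Fix $t$ with $n_t>0$. Let $W_s=H^0(\Phi_t,\omega-s\Gamma)$, so that $\dim W_0=g$, and let $G_s=W_s/W_{s+1}$. In what follows, $C$ ranges over the components of $\Phi_t$ of multiplicity one, and $a_C=H\cdot C$.

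The regular differentials on the normalization of $C$, extended by zero, form a subspace $V_C\subset W_0$ of dimension $\gamma(C)$. These subspaces are independent. If $a_C=0$, then $V_C\subset W_s$ for all $s$. Hence
$$\sum_s\dim G_s\le g-\sum_{a_C=0}\gamma(C).$$
If $a_C>0$, let $p_{C,s}$ be the dimension of the image of $V_C\cap W_s$ in $G_s$. Then $\sum_sp_{C,s}=\gamma(C)$. This image consists of sections supported on the $a_C$ reduced points of $\Gamma\cap C$.

Fix $b\in\pi^{-1}(t)$ and a set $T$ of size $u_s$. Let $\xi_{C,s}$ be the number of $i\in T$ with $z_i(b)\in C$. Let $\widehat T$ be the union of the connected components of the scheme $\Gamma\cap\Phi_t$ that contain some $z_i(b)$ with $i\in T$.

Restriction from $\mathcal U_s|_t$ to $\widehat T$ factors through $G_s$, so its rank is at most
$$\dim G_s-\sum_{a_C>0}(p_{C,s}-\xi_{C,s})_+ .$$
Each vector in a basis of its kernel gives a column of the evaluation matrix divisible by a local parameter of $\mathbb P^1$ at $t$. Summing over $s$ and averaging over $T$, we obtain
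$$o_t\ge\sum_{a_C=0}\gamma(C)+\sum_{a_C>0}\sum_s\mathbb E\,(p_{C,s}-\xi_{C,s})_+ .$$

Put $\eta_t=g-\sum_C\gamma(C)$. We have $2x_+=|x|+x$, $\ \mathbb E\,\xi_{C,s}=a_Cu_s/d$, and $\sum a_C\le d$. Therefore
$$\eta_t+2o_t\ge\sum_{a_C>0}\sum_s\mathbb E\,|\xi_{C,s}-p_{C,s}| .$$

Each factor counted by $n_t$ gives a component $C$ birational to a plane curve of degree $a_C\le d/2$. Its differentials are represented by forms of degree $a_C-3$, so $p_{C,s}\le(a_C-2)_+$. If $p_{C,s}=0$, the corresponding expectation is at least $u_s/d$. Otherwise it is at least $2/5$, by Lemma 3(i). Since $u_s\le d$,
$$\eta_t+2o_t\ge\frac{2g}{5d}\,n_t.\tag{21}$$

**An upper bound for $\eta_t$.** Pass to the relatively minimal model $X_0$, with Euler contributions $\delta_t^0$. Components of positive genus survive with the same multiplicities. The fibre still has a component of multiplicity one, since it admits a local section.

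Every fibre component $C'$ on $X_0$ satisfies $K\cdot C'\ge\max(0,2\gamma(C')-2)$. So on $X_0$,
$$g-p_a(\Theta_t)\ge\tfrac12K\cdot Z_t\ge\sum_{C'\text{ multiple}}(\gamma(C')-1).$$
Now (2) gives $\delta_t^0\ge\eta_t$.

By Noether's formula, $\sum\delta_t^0=12\lambda-K_{X_0/\mathbb P^1}^2$. A relatively minimal fibration of genus $g\ge1$ has $K_{X_0/\mathbb P^1}^2\ge0$. This is Arakelov's theorem for $g\ge2$ (see [Be]), and the square is zero for $g=1$. Summing (21) and using (20),
$$\frac{2g}{5d}\sum_tn_t\le12\lambda+2(2gh-\lambda)\le14gh .$$
This is (18), and Theorem B is proved. ∎

## 5. Consequences

**Several parameters.** In the setting of [FS], let $F(\mathbf a;x,y)$ be absolutely irreducible of degree $d\ge2$ in $(x,y)$. Suppose its coefficients are coprime polynomials of degree at most $h$ in the parameters $\mathbf a$. Consider the locus of parameters where the degree-$d$ homogenization of $F$ becomes reducible. Its hypersurface part has degree at most $39dh$, and at most $3(d-1)$ if $h=1$. This follows by restricting to a general line in the parameter space.

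**The bound $\rho\le d^2-1$ is not attained for any $d\ge4$.** Theorem B shows this for large $d$, and Lemma 1 gives it for all $d\ge4$, as follows.

In the notation of §3.1, the rank of $\operatorname{Pic}X$ gives $\rho\le n-1\le d^2-1$. Equality forces all $m_i=1$, so that $g=\binom{d-1}2$ and $\sum\delta_t=3(d-1)^2$. If $F_t$ has $\nu$ components, then (2) gives
$$\delta_t\ge\binom{d-1}2-\binom{d-\nu}2+\nu-1\ge\frac{(\nu-1)d}2 .$$
Thus $\rho\le6(d-1)^2/d$, which is less than $d^2-1$ for $d\ge4$. Together with Theorem B, this answers the optimality question of [Vi, AHS, BC] in characteristic zero.
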